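\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[marginratio=1:1]{geometry}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Seq}{S_{\mathrm{eq}}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{ques}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fct}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{clm}{Claim}

\title{Regional proximality and lattices in special linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
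\keywords{Minimal flows, regionally proximal relation, lattices, Steinberg groups}
\subjclass[2020]{37B05, 22E40, 37A15, 19C20}

\begin{document}

\begin{abstract}
In every minimal flow of an amenable group, the regionally proximal relation is an equivalence relation, and the quotient by it is the maximal equicontinuous factor. We show that this property does not characterize amenability: every lattice in $\SL_n(\R)$, $n\geq 4$, has it. The main tool is a description, in terms of a compact group, of the invariant Borel relations on flows of lattices in $\SL_n(\R)$, $n\geq 3$.

We deduce that for $n\geq4$, every finite partition of $\SL_n(\Z)$ has a cell $B$ such that $BB^{-1}BB^{-1}$ contains a congruence subgroup. We also show that the bound on $n$ in the main theorem is sharp. For $n\geq2$, the following are equivalent:
\begin{enumerate}
\item regional proximality is an equivalence relation in every minimal flow of $\SL_n(\Z)$,
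\item $n\geq 4$.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}

This paper brings the rigidity of higher rank lattices to bear on a classical problem of abstract topological dynamics, the description of the maximal equicontinuous factor of a minimal flow.

Ellis and Gottschalk \cite{EG} introduced the regionally proximal relation $Q$. They showed that the maximal equicontinuous factor is the quotient by the smallest closed, invariant equivalence relation containing $Q$. The relation $Q$ is closed, invariant, reflexive and symmetric, so this description becomes explicit exactly when $Q$ is transitive. Veech \cite{Ve} proved transitivity for minimal flows of abelian groups, and Ellis and Keynes \cite{EK} found more general sufficient conditions. McMahon \cite{Mc2} proved it for all minimal flows with an invariant probability measure, and hence for all minimal flows of amenable groups. On the other hand, $Q$ need not be transitive \cite{Mc1}; for instance, there are counterexamples for free groups. Further criteria for individual flows can be found in \cite{AEE,Au2,AGN}. At the level of groups, these results leave the following question.

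\begin{ques}\label{q:main}
Let $\Gamma$ be a discrete group such that $Q$ is an equivalence relation in every minimal $\Gamma$-flow. Must $\Gamma$ be amenable?
\end{ques}

To our knowledge, no non-amenable discrete group was known to have this property. We answer the question in the negative. Theorem~\ref{thm:main} says that the property holds for every lattice in $\SL_n(\R)$ with $n\geq4$. No assumption is made on the minimal flow, not even metrizability. As a consequence, the Bogolyubov--F\o lner theorem on fourfold difference sets \cite{Fo} holds for finite partitions of these lattices.

Higher rank, or property (T), is not enough for this conclusion: in Section~\ref{sec:low} we show that it fails for $\SL_3(\Z)$. The difference between $n=3$ and $n=4$ comes from the double cover of $\SL_n(\R)$. The preimage of the big Bruhat cell in this cover has $2^n$ connected components, and all of them have the identity in their closure if and only if $n\geq4$.

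Let us outline the proof and indicate the origin of its ingredients. A pair of points which is not regionally proximal gives rise to a closed, invariant relation $R$ which has nonempty interior and misses the diagonal. In place of an invariant measure we use Furstenberg's boundary map. The relation $R$ then produces a Hilbert space on which two opposite Borel subgroups act, and we show that their root subgroups satisfy the Steinberg relations. Steinberg relations and symbols were used in a similar spirit by Damjanovi\'c and Katok \cite{DK}, for cocycles over Weyl chamber flows. The outcome is that, almost everywhere, $R$ is pulled back from a homogeneous space of a compact group, with a twist given by the Bruhat decomposition. This is akin to Ozawa's rigidity theorem for quasi-homomorphisms \cite{Oz}, which we do not use. For $n\geq 4$, the twist takes a dense set of values arbitrarily near the identity, so it can be averaged out. Here we reprove a count of signs due to Alves and Saldanha \cite{AS}. Finally, we pass from a measurable factor to a continuous one by adapting McMahon's semicontinuity argument \cite{Mc2}.

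Section~\ref{sec:prel} fixes the notation and collects the facts which we quote. In Section~\ref{sec:model}, we construct the compact model of an invariant relation (Theorem~\ref{thm:model}). Section~\ref{sec:cell} contains the computations in the big cell. In Section~\ref{sec:main}, we state the main theorem, derive its corollaries, and prove it. Section~\ref{sec:low} treats $n=2,3$ and concludes with the equivalence stated in the abstract.

\section{Preliminaries}\label{sec:prel}

\subsection{Topological dynamics}

Our reference is \cite{Au}. A \emph{$\Gamma$-flow}, for a discrete group $\Gamma$, is a nonempty compact Hausdorff space $X$ on which $\Gamma$ acts by homeomorphisms. It is \emph{minimal} if all orbits are dense.

\begin{dfn}
A pair $(x_1,x_2)\in X^2$ is \emph{regionally proximal} if for all open sets $U\ni x_1$ and $V\ni x_2$, the closure of $\Gamma(U\times V)$ meets the diagonal. The set of such pairs is denoted by $Q$. By $\Seq$ we denote the set of pairs which are identified in every equicontinuous factor of $X$.
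\end{dfn}

\begin{fct}[\cite{EG}]\label{fct:EG}
$\Seq$ is the smallest closed, invariant equivalence relation containing $Q$, and $X/\Seq$ is equicontinuous. In particular, $Q$ is an equivalence relation if and only if $Q=\Seq$.
\end{fct}

We will produce equicontinuous factors by means of the next lemma.

\begin{lem}\label{lem:extension}
Let $X$ be a minimal $\Gamma$-flow, $X_0\subseteq X$ a nonempty invariant set, and $Y$ a complete metric space on which $\Gamma$ acts by isometries. Then every continuous, equivariant map $\theta\colon X_0\to Y$ extends to a continuous, equivariant map $X\to Y$.
\end{lem}

\begin{proof}
For $\varepsilon>0$, consider the union of all open $O\subseteq X$ for which $\theta[O\cap X_0]$ has diameter less than $\varepsilon$. It is open, invariant and nonempty, so it equals $X$. Since $X_0$ is dense and $Y$ is complete, $\theta$ has a limit at every point of $X$. These limits define the extension.
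\end{proof}

\subsection{The double cover of $\SL_n(\R)$}

Let $n\geq2$. Throughout the paper, $G$ is the connected double cover of $\SL_n(\R)$, and $\{\pm1\}$ is the kernel of the covering map. The preimage of a lattice in $\SL_n(\R)$ is a lattice in $G$, so we will work with lattices in $G$.

For $i\neq j$, let $u_{ij}(t)$ be the one-parameter subgroup of $G$ lifting the elementary matrices. Let $N^+$ and $N^-$ be generated by these subgroups with $i<j$ and $i>j$, respectively. They project isomorphically onto the unitriangular groups, and together they generate $G$. Let $D$ be the preimage of the diagonal group, $A$ its identity component, and $P^\pm=DN^\pm$. We identify $A$ with the group of positive diagonal matrices of determinant $1$. Each element of $N^+\cup N^-$ has $A$-conjugates arbitrarily close to $1$. Multiplication maps $N^-\times A\times N^+$ homeomorphically onto an open subset of $G$.

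The preimage of $\SO(n)$ is $\Spin(n)$. We realize it in the even part of the Clifford algebra with anticommuting generators $e_1,\dots,e_n$ of square $-1$. The monomials $e_I$ with $|I|$ even form an orthonormal basis for an inner product which is invariant under left multiplication by $\Spin(n)$. The group $M:=D\cap\Spin(n)$ consists of the $2^n$ elements $\pm e_I$, and $D=M\times A$.

Fix $w\in\Spin(n)$ lifting an antidiagonal matrix. It normalizes $D$ and interchanges $N^+$ and $N^-$. The \emph{big cell} $\Omega:=N^+wDN^+$ is open and conull in $G$. Each $h\in\Omega$ is uniquely of the form
\[
h=u\,w\,b(h)\,u',\qquad u,u'\in N^+,\quad b(h)\in D,
\]
and the map $b\colon\Omega\to D$ is continuous.

\subsection{Steinberg groups}

For $n\geq3$ and a commutative ring $F$, the group $\St_n(F)$ has generators $x_{ij}(s)$, for $i\neq j$ and $s\in F$, subject to $x_{ij}(s)x_{ij}(t)=x_{ij}(s+t)$ and
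\begin{equation}\label{eq:St}
[x_{ij}(s),x_{kl}(t)]=
\begin{cases}
x_{il}(st)&\text{if } j=k,\ i\neq l,\\
1&\text{if } j\neq k,\ i\neq l.
\end{cases}
\end{equation}
For units $s,t$, put
\begin{gather*}
w_{ij}(s)=x_{ij}(s)x_{ji}(-s^{-1})x_{ij}(s),\qquad h_{ij}(s)=w_{ij}(s)w_{ij}(-1),\\
\{s,t\}=h_{12}(st)h_{12}(s)^{-1}h_{12}(t)^{-1}.
\end{gather*}

\begin{fct}\label{fct:K2}
Let $n\geq3$.
\begin{enumerate}
\item \cite[\S9]{Mi} The kernel of $\St_n(\R)\to\SL_n(\R)$ is central and is generated by the symbols $\{s,t\}$. The symbols are bimultiplicative and skew-symmetric, and $\{s,-s\}=1$.
\item \cite[Theorem 10.1]{Mi} The kernel of $\St_n(\Z)\to\SL_n(\Z)$ has order $2$ and is generated by $\{-1,-1\}=w_{12}(1)^4$.
\item \cite{DS} The kernel $K_2(\Z/4)$ of the map of stable groups $\St(\Z/4)\to\SL(\Z/4)$ has order $2$ and is generated by $\{-1,-1\}$.
\end{enumerate}
\end{fct}

The following consequence is well known (see \cite{Mo} and the appendix of \cite{Mi}). We prove it in the form which we need.

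\begin{lem}\label{lem:St}
Let $n\geq3$, and let $x_{ij}\colon\R\to H$ be continuous one-parameter subgroups of a Hausdorff topological group $H$ which satisfy \eqref{eq:St}. Then there is a continuous homomorphism $G\to H$ sending each $u_{ij}(s)$ to $x_{ij}(s)$.
\end{lem}

\begin{proof}
We have a homomorphism $\St_n(\R)\to H$. The image $c(s,t)$ of $\{s,t\}$ depends continuously on $(s,t)$. For $s>0$ we have $c(s,-1)=c(\sqrt s,1)=1$, and so $c(s,s)=c(s,-s)c(s,-1)=1$. Thus $c(s^p,s^q)=1$ for all integers $p,q$. By continuity, $c(s,t)=1$ whenever $s,t>0$. It follows that $c(s,t)=1$ whenever at least one of $s,t$ is positive.

Let $K_0$ be generated by the symbols with a positive entry. Our homomorphism factors through $\St_n(\R)/K_0$, which is an extension of $\SL_n(\R)$ by a group of order at most $2$. The elements $u_{ij}(s)$ of $G$ satisfy \eqref{eq:St} up to sign, and hence exactly, by continuity. So the above also applies to $G$ in place of $H$. It gives an epimorphism $\St_n(\R)/K_0\to G$ over $\SL_n(\R)$, which must be an isomorphism. This yields the required homomorphism $G\to H$.

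It is continuous on the open set $N^-AN^+$, and hence everywhere. Indeed, $N^\pm$ are parametrized by ordered products of root subgroups, and $A$ by the images of the products $\prod_i h_{i,i+1}(s_i)$ with $s_i>0$.
\end{proof}

\subsection{Ergodic theory of lattices}

In this subsection, $\Gamma$ is a lattice in $G$. We normalize the Haar measure $dg$ so that $\Gamma\backslash G$ has measure $1$. We will use Mautner's lemma: in a continuous unitary representation of $P^\pm$, every $A$-invariant vector is $N^\pm$-invariant.

\begin{fct}[Furstenberg; see {\cite[Proposition 4.3.9]{Zi}}]\label{fct:boundary}
For every metrizable $\Gamma$-flow $X$ there is a measurable map $G/P^+\to\Prob(X)$ which is $\Gamma$-equivariant almost everywhere.
\end{fct}

\begin{fct}[Mackey's imprimitivity theorem; see {\cite[Chapter 6]{Fol}}]\label{fct:Mackey}
Let a separable Hilbert space $E$ carry a normal unital representation of $L^\infty(\Gamma\backslash G)$ and a continuous unitary representation $\pi_0$ of $G$. Assume that $\pi_0(h)F\pi_0(h)^{-1}=F(\,\cdot\,h)$ for all $h\in G$ and $F\in L^\infty(\Gamma\backslash G)$. Then there is a unitary representation $(\tau,\cV)$ of $\Gamma$ such that $E$ is isomorphic to the space of maps $\xi\colon G\to\cV$ which satisfy $\xi(\gamma g)=\tau(\gamma)\xi(g)$ and are square integrable on $\Gamma\backslash G$. Here $G$ acts by right translations, and $L^\infty(\Gamma\backslash G)$ by multiplication. Every bounded operator commuting with both actions is given by applying pointwise one operator on $\cV$ which commutes with $\tau$.
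\end{fct}

The next lemma is a variant of the metric ergodicity of $\Gamma$ on $G/D$ (cf.\ \cite{BF}).

\begin{lem}\label{lem:constant}
Let $Y$ be a separable metric space with commuting isometric actions of $\Gamma$ and $D$. Let $\lambda\colon G\to Y$ be measurable. Assume that for all $\gamma\in\Gamma$ and $d\in D$ we have $\lambda(\gamma gd)=\gamma d^{-1}\lambda(g)$ for almost every $g$. Then $\lambda$ is almost everywhere equal to a point fixed by $\Gamma$ and $D$.
\end{lem}

\begin{proof}
We may assume that the metric is bounded. For $h\in G$, put
\[
\delta(h)=\int_{\Gamma\backslash G}\dist(\lambda(gh),\lambda(g))\,dg.
\]
Then $\delta(hh')\leq\delta(h)+\delta(h')$, and $\delta(dhd^{-1})=\delta(h)$ for $d\in D$. By Lusin's theorem, $\delta(h)\to0$ as $h\to1$. Hence $\delta$ vanishes on $N^+\cup N^-$, and therefore on $G$. By Fubini's theorem, $\lambda$ is almost everywhere constant. Its value is fixed by equivariance.
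\end{proof}

We let $\Gamma$ act on $G\times X$ diagonally on the left, and $G$ by right translations of the first coordinate.

\begin{lem}\label{lem:ergodic}
For every metrizable $\Gamma$-flow $X$ there is a Borel map $g\mapsto\mu_g$ from $G$ to $\Prob(X)$ with the following properties:
\begin{enumerate}
\item $\mu_{gp}=\mu_g$ for all $g\in G$ and $p\in P^+$;
\item $\mu_{\gamma g}=\gamma\mu_g$ for all $\gamma\in\Gamma$ and almost all $g$;
\item the measure $m^+:=\int_G\delta_g\otimes\mu_g\,dg$ on $G\times X$ is ergodic for the joint action of $\Gamma$ and $P^+$.
\end{enumerate}
\end{lem}

\begin{proof}
Modulo null sets, the maps from Fact~\ref{fct:boundary} form a nonempty, convex, weak$^*$ compact subset of the dual of $L^1(G/P^+,C(X))$. Take an extreme point and view it as a map on $G$. Then (1) and (2) hold.

Let $B\subseteq G\times X$ be invariant modulo $m^+$-null sets. By Lemma~\ref{lem:constant}, $\mu_g(B_g)$ is almost everywhere constant. If the constant were in $(0,1)$, then conditioning $\mu_g$ on $B_g$ and on its complement would give two distinct equivariant maps on $G/P^+$. This would contradict extremality.
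\end{proof}

\section{Compact models for invariant relations}\label{sec:model}

In this section, $n\geq3$, $\Gamma$ is a lattice in $G$, and $X$ is a metrizable $\Gamma$-flow, not necessarily minimal. We fix $(\mu_g)$ and $m^+$ as in Lemma~\ref{lem:ergodic}.

\begin{thm}\label{thm:model}
Let $R\subseteq X^2$ be a $\Gamma$-invariant Borel relation. Then there are:
\begin{itemize}
\item a compact metrizable group $C$ and a continuous homomorphism $\Gamma\times D\to C$ with dense image,
\item a compact homogeneous space $Z$ of $C$, with invariant probability measure $\zeta$,
\item Borel maps $\chi\colon G\times X\to Z$ and $\kappa\colon Z^2\to[0,1]$,
\end{itemize}
such that the following hold for all $\gamma\in\Gamma$, $d\in D$, $u\in N^+$ and $h\in\Omega$.
\begin{enumerate}
\item $\chi(\gamma gdu,\gamma x)=\gamma d^{-1}\chi(g,x)$ for $m^+$-almost all $(g,x)$.
\item $\chi(g,\cdot)_*\mu_g=\zeta$ for almost all $g$.
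\item $\kappa(\gamma dz,\gamma(w^{-1}dw)z')=\kappa(z,z')$ for all $z,z'\in Z$.
\item For almost all $g$ and $\mu_g\otimes\mu_{gh}$-almost all $(x,y)$,
\[
1_R(x,y)=\kappa\big(\chi(g,x),\,b(h)\chi(gh,y)\big).
\]
\end{enumerate}
\end{thm}

Here $\Gamma$ and $D$ act on $Z$ through the two factors of $\Gamma\times D$, so their actions commute.

\begin{proof}
Put $m^-=\int_G\delta_g\otimes\mu_{gw}\,dg$. This measure is invariant under $\Gamma$ and under $P^-=wP^+w^{-1}$. Thus $m^\pm$ induce $P^\pm$-invariant probability measures on the locally compact space $\Gamma\backslash(G\times X)$. Let $\cH^\pm$ be the corresponding $L^2$-spaces. They carry the continuous unitary representations
\[
(\pi^\pm(p)f)(g,x)=f(gp,x),\qquad p\in P^\pm.
\]
The spaces $\cH^+$ and $\cH^-$ are direct integrals over $\Gamma\backslash G$, with fibres $L^2(\mu_g)$ and $L^2(\mu_{gw})$. Recall that a bounded operator $B$ between such direct integrals which commutes with $L^\infty(\Gamma\backslash G)$ is \emph{decomposable}, i.e.\ given by a measurable field of operators $B_g$. We extend such fields to $G$ by $\Gamma$-equivariance.

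Define $K\colon\cH^-\to\cH^+$ by
\[
(Kf)(g,x)=\int_X1_R(x,y)f(g,y)\,d\mu_{gw}(y).
\]
This operator is decomposable, and its fibres have Hilbert--Schmidt norm at most $1$. It intertwines the two representations of $D$. Put $T=KK^*$.

\begin{clm}
$T$ commutes with $\pi^+(P^+)$, and $K^*K$ commutes with $\pi^-(P^-)$.
\end{clm}

\begin{proof}[Proof of Claim 1]
The operator $T$ is given by the kernel
\[
k(g,x,x')=\int_X1_R(x,y)1_R(x',y)\,d\mu_{gw}(y).
\]
We regard $k$ as a vector in $L^2(\Gamma\backslash(G\times X^2))$, for the $P^+$-invariant measure with fibres $\mu_g\otimes\mu_g$. It is $D$-invariant, so it is $P^+$-invariant by Mautner's lemma. This gives the first assertion. The second is symmetric.
\end{proof}

Let $E\subseteq\cH^+$ be the closure of the range of $T$, and let $K=T^{1/2}J$ be the polar decomposition. The partial isometry $J$ maps $(\ker K^*K)^\perp$ onto $E$. It is decomposable, it intertwines the representations of $D$, and $JK^*KJ^*=T$. By Claim 1, we can define unitary operators on $E$ by
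\[
\pi(p)=\pi^+(p)\quad(p\in P^+),\qquad \pi(p)=J\pi^-(p)J^*\quad(p\in P^-).
\]
These are continuous representations of $P^+$ and of $P^-$ which agree on $D$. They commute with $T$ and satisfy
\begin{equation}\label{eq:cov}
\pi(p)F\pi(p)^{-1}=F(\,\cdot\,p),\qquad F\in L^\infty(\Gamma\backslash G).
\end{equation}

\begin{clm}
The operators $x_{ij}(s):=\pi(u_{ij}(s))$ satisfy the relations \eqref{eq:St}.
\end{clm}

\begin{proof}[Proof of Claim 2]
For a decomposable operator $B$ on $\cH^+$, put
\[
|B|=\Big(\int_{\Gamma\backslash G}\|B_gT_g\|_{\mathrm{HS}}^2\,dg\Big)^{1/2}.
\]
This seminorm has three properties.
\begin{enumerate}
\item[(a)] If $|B|=0$, then $B$ vanishes on $E$.
\item[(b)] $|\pi^+(a)B\pi^+(a)^{-1}|=|B|$ for $a\in A$.
\item[(c)] If a bounded sequence $B_r$ tends to $0$ strongly, then $|B_r|\to0$.
\end{enumerate}
Property (a) is clear. Property (b) holds because $T$ commutes with $\pi^+(a)$, which only translates the base. For (c), replace $T$ in the definition of $|B|$ by a field with an arbitrary $L^2$-kernel $k'$. The resulting number is at most $\|B\|\,\|k'\|_2$. If $k'=f(g,x)f'(g,x')$ with $f'$ bounded, it is also at most $\|f'\|_\infty\|Bf\|$. Finite sums of such products approximate $k$, so (c) follows.

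Fix indices $i,j,k,l$ as in \eqref{eq:St}. Let $B(s,t)$ be the left-hand side of that relation times the inverse of the right-hand side, extended by the identity on $E^\perp$. The relation holds in $G$, so $B(s,t)$ is decomposable by \eqref{eq:cov}. Since $(k,l)\neq(j,i)$, there is $a\in A$ such that both $\alpha:=a_i/a_j$ and $\beta:=a_k/a_l$ are less than $1$. Then
\[
\pi^+(a)^rB(s,t)\pi^+(a)^{-r}=B(\alpha^rs,\beta^rt),
\]
which tends strongly to the identity as $r\to\infty$. By (b) and (c), $|B(s,t)-1|=0$. By (a), $B(s,t)=1$.
\end{proof}

By Lemma~\ref{lem:St}, there is a continuous unitary representation $\pi_0$ of $G$ on $E$ which agrees with $\pi$ on $N^+$ and $N^-$. These subgroups generate $G$, so $\pi_0$ commutes with $T$ and satisfies \eqref{eq:cov} for all $p\in G$. It need not agree with $\pi$ on $D$. Put $\rho(d)=\pi(d)\pi_0(d)^{-1}$ for $d\in D$.

\begin{clm}
$\rho$ is a continuous unitary representation of $D$ which commutes with $T$, $\pi_0(G)$ and $L^\infty(\Gamma\backslash G)$. For $d\in D$ and $u\in N^\pm$, we have $\pi(du)=\rho(d)\pi_0(du)$.
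\end{clm}

\begin{proof}[Proof of Claim 3]
Conjugations by $\pi(d)$ and by $\pi_0(d)$ have the same effect on $T$, on $L^\infty(\Gamma\backslash G)$ and on each $x_{ij}(s)$. This gives the commutation statements. In particular,
\[
\pi(dd')=\rho(d)\pi_0(d)\rho(d')\pi_0(d')=\rho(d)\rho(d')\pi_0(dd'),
\]
so $\rho$ is a homomorphism. The rest is immediate.
\end{proof}

Using Fact~\ref{fct:Mackey}, identify $E$ with the space induced from a unitary representation $(\tau,\cV)$ of $\Gamma$. Then $T|_E$ and $\rho(d)$ come from operators $T_0$ and $\rho_0(d)$ on $\cV$. The operator $T_0$ is positive and injective. It commutes with the continuous representation $(\gamma,d)\mapsto\tau(\gamma)\rho_0(d)$ of $\Gamma\times D$.

The inclusion $E\to\cH^+$ and the isometry $J^*\colon E\to\cH^-$ are decomposable. Denote their fibres by
\[
\Phi_g\colon\cV\to L^2(\mu_g),\qquad\Psi_g\colon\cV\to L^2(\mu_{gw}).
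\]
For almost all $g$, these are isometries and $K_g=\Phi_gT_0^{1/2}\Psi_g^*$. Therefore $T_0^{1/2}$ is a Hilbert--Schmidt operator. So $\cV$ is the orthogonal sum of its eigenspaces, which are finite-dimensional and invariant under $\Gamma\times D$.

Let $Y_0$ be the product of the duals of these eigenspaces, with the contragredient action of $\Gamma\times D$. Define Borel maps $\varphi,\psi\colon G\times X\to Y_0$, up to null sets for $m^+$ and $m^-$ respectively, by
\[
\varphi(g,x)(v)=(\Phi_gv)(x),\qquad\psi(g,x)(v)=(\Psi_gv)(x),
\]
where $v$ is an eigenvector. For $p=du\in P^+$ and $\xi\in E$, Claim 3 says that $\Phi_{gp}\xi(gp)=\Phi_g\rho_0(d)\xi(gp)$. Hence $\Phi_{gp}=\Phi_g\rho_0(d)$ for almost all $g$. The same holds for $\Psi$ and $P^-$. Together with $\Gamma$-equivariance, this gives
\begin{equation}\label{eq:equiv}
\begin{aligned}
\varphi(\gamma gdu,\gamma x)&=\gamma d^{-1}\varphi(g,x)&&(u\in N^+),\\
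\psi(\gamma gdu,\gamma x)&=\gamma d^{-1}\psi(g,x)&&(u\in N^-),
\end{aligned}
\end{equation}
almost everywhere, for each fixed $\gamma,d,u$.

Choose an orthonormal basis $(v_i)$ of $\cV$ with $T_0^{1/2}v_i=\lambda_iv_i$. For $\xi,\xi'\in Y_0$, let $\kappa_r(\xi,\xi')$ be the sum of the terms $\lambda_i\xi(v_i)\overline{\xi'(v_i)}$ over the indices with $\lambda_i\geq1/r$. Each $\kappa_r$ is continuous and invariant under the diagonal action of $\Gamma\times D$. For almost all $g$, the squared distance in $L^2(\mu_g\otimes\mu_{gw})$ between $1_R(x,y)$ and $\kappa_r(\varphi(g,x),\psi(g,y))$ equals $\sum_{\lambda_i<1/r}\lambda_i^2$.

Pass to a subsequence along which these errors are summable. Let $\kappa_\infty$ be the pointwise limit of that subsequence where the limit exists and lies in $[0,1]$, and $0$ elsewhere. Then $\kappa_\infty$ is Borel and invariant under $\Gamma\times D$. For almost all $g$,
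\begin{equation}\label{eq:kernel}
1_R(x,y)=\kappa_\infty(\varphi(g,x),\psi(g,y))\qquad\mu_g\otimes\mu_{gw}\text{-almost everywhere}.
\end{equation}

We now assemble the model. Let $\Gamma\times D$ act on $Y=Y_0\times Y_0$ by
\[
\gamma(\xi_1,\xi_2)=(\gamma\xi_1,\gamma\xi_2),\qquad d(\xi_1,\xi_2)=(d\xi_1,(wdw^{-1})\xi_2).
\]
This is a countable product of finite-dimensional unitary representations. Let $C$ be the closure of the image of $\Gamma\times D$ in the product of the corresponding unitary groups. Put
\[
\chi(g,x)=(\varphi(g,x),\psi(gw^{-1},x)),\qquad\kappa((\xi_1,\xi_2),(\xi_1',\xi_2'))=\kappa_\infty(\xi_1,\xi_2').
\]
Property (1) follows from \eqref{eq:equiv}, and (3) from the invariance of $\kappa_\infty$.

The orbits of the compact group $C$ on the Polish space $Y$ are separated by countably many invariant Borel sets. So, by (1) and the ergodicity of $m^+$, almost all values of $\chi$ lie in one orbit $Z$. After changing $\chi$ on a null set, all of them do. Now apply Lemma~\ref{lem:constant} to $g\mapsto\chi(g,\cdot)_*\mu_g$, using a $C$-invariant compatible metric on $\Prob(Z)$. This map is almost everywhere equal to a measure fixed by $\Gamma\times D$, and hence by $C$. This proves (2).

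Finally, let $h=uwb(h)u'\in\Omega$. We have $\mu_{gu}=\mu_g$ and $\mu_{guw}=\mu_{gh}$. Formula \eqref{eq:kernel} at the point $gu$ reads $1_R(x,y)=\kappa(\chi(gu,x),\chi(guw,y))$. By (1), almost everywhere we have $\chi(gu,x)=\chi(g,x)$ and $\chi(guw,y)=b(h)\chi(gh,y)$. This proves (4).
\end{proof}

\section{Lemmas on the big cell}\label{sec:cell}

Here we determine which values the twist $b(h)$ takes when $h$ is close to the identity. We allow any $n\geq2$.

\subsection{Products of elementary matrices}

For $p\neq q$ and $t>0$, let $a_{pq}(t)\in A$ have entries $t$ and $t^{-1}$ in the positions $p$ and $q$, and $1$ elsewhere. For $1\leq i<n$ and $t\neq0$, put
\[
s_i(t)=u_{i,i+1}(-1/t)\,u_{i+1,i}(t)\,u_{i,i+1}(-1/t),\qquad s_i=s_i(1).
\]
Then $s_i(t)$ lifts the matrix with the block $\left(\begin{smallmatrix}0&-1/t\\t&0\end{smallmatrix}\right)$ in the positions $i,i+1$, and $s_i(-1)=s_i^{-1}$. By continuity,
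\begin{equation}\label{eq:si}
s_i(t)=s_i^{\sgn t}\,a_{i,i+1}(|t|).
\end{equation}

Let $\ell=n(n-1)/2$. Fix a reduced word $(i_1,\dots,i_\ell)$ for the longest element of the symmetric group on $n$ letters; for $n=3$, take $(1,2,1)$. For $\epsilon\in\{\pm1\}^\ell$ and $t\in(\R\setminus\{0\})^\ell$, define
\[
x_\epsilon=s_{i_1}^{\epsilon_1}\cdots s_{i_\ell}^{\epsilon_\ell}\in wM,\qquad
y(t)=u_{i_1+1,i_1}(t_1)\cdots u_{i_\ell+1,i_\ell}(t_\ell)\in N^-.
\]
Let $(p_j,q_j)$ be the preimage of $(i_j,i_j+1)$ under the permutation induced by $s_{i_{j+1}}\cdots s_{i_\ell}$. These pairs are the inversions of the longest permutation. So each two-element subset of $\{1,\dots,n\}$ occurs exactly once as $\{p_j,q_j\}$.

\begin{lem}\label{lem:bruhat}
Let $\epsilon_j=\sgn t_j$. Then $y(t)\in\Omega$ and
\[
b(y(t))=w^{-1}x_\epsilon\prod_{j=1}^{\ell}a_{p_jq_j}(|t_j|).
\]
\end{lem}

\begin{proof}
By definition, $u_{i+1,i}(r)\in N^+s_i(r)N^+$. Write $N^+=u_{i,i+1}(\R)N_i$, where $N_i$ is generated by the other root subgroups of $N^+$. Then $s_i(r)$ normalizes $N_i$. Suppose that $v$ lifts a monomial matrix whose permutation becomes longer when multiplied on the right by the transposition $(i\ i+1)$. Then $vu_{i,i+1}(\R)v^{-1}\subseteq N^+$, and therefore $vN^+s_i(r)\subseteq N^+vs_i(r)N^+$.

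Since our word is reduced, induction gives $y(t)\in N^+s_{i_1}(t_1)\cdots s_{i_\ell}(t_\ell)N^+$. It remains to use \eqref{eq:si} and to move all factors from $A$ to the right.
\end{proof}

\subsection{Counting signs}

The multiplicities in the following proof were computed in \cite{AS}. We include the short argument.

\begin{lem}\label{lem:signs}
The elements $x_\epsilon$ exhaust the coset $wM$ if and only if $n\geq4$.
\end{lem}

\begin{proof}
For $x\in wM$, let $r(x)$ be the number of $\epsilon$ with $x_\epsilon=x$. Changing $\epsilon_j$ multiplies the image of $x_\epsilon$ in $\SO(n)$ on the right by the diagonal matrix with $-1$ in the positions $p_j,q_j$ and $1$ elsewhere. These matrices generate the group $M/\{\pm1\}$, which is elementary abelian of order $2^{n-1}$. Hence
\[
r(x)+r(-x)=2^{\ell-n+1}.
\]

Each $s_i$ lifts a quarter turn, so it has the form $\pm(1\pm e_ie_{i+1})/\sqrt2$. Thus $s_i+s_i^{-1}=\pm\sqrt2$ in the Clifford algebra, and
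\begin{equation}\label{eq:sum}
\sum_{x\in wM}r(x)\,x=\prod_{j=1}^\ell(s_{i_j}+s_{i_j}^{-1})=\pm2^{\ell/2}.
\end{equation}
The coset $wM$ consists of an orthonormal basis and its negative, and it does not contain $\pm1$. Taking the inner product of \eqref{eq:sum} with $x\in wM$, we get
\[
|r(x)-r(-x)|=2^{\ell/2}|\langle x,1\rangle|<2^{\ell/2}.
\]
If $n\geq4$, then $\ell\geq2(n-1)$, so $2^{\ell/2}\leq2^{\ell-n+1}$. It follows that $r(x)>0$.

If $n=2$, there are two products and $|wM|=4$. If $n=3$, there are eight products and $|wM|=8$. If they exhausted $wM$, then all $r(x)$ would equal $1$, and the sum in \eqref{eq:sum} would vanish.
\end{proof}

\begin{cor}\label{cor:dense}
Let $n\geq4$, and let $f\colon D\to L$ be a continuous homomorphism with dense image into a compact metrizable group. Then $f[b[O\cap\Omega]]$ is dense in $L$ for every neighborhood $O$ of $1$ in $G$.
\end{cor}

\begin{proof}
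Choose $\delta>0$ such that $y(t)\in O$ whenever $0<|t_j|<\delta$ for all $j$. Let $A_\delta$ be the set of products $\prod_ja_{p_jq_j}(r_j)$ with $0<r_j<\delta$. By Lemmas~\ref{lem:bruhat} and~\ref{lem:signs}, $b[O\cap\Omega]\supseteq MA_\delta$.

In logarithmic coordinates, $A_\delta$ is a translate of a nonempty open convex cone. So it contains a translate of each finite subset of $A$. Fix an invariant metric on $L$. For every $\varepsilon>0$, some finite subset of $A$ has $\varepsilon$-dense image in $\overline{f[A]}$, and then so does each of its translates. Thus $f[A_\delta]$ is dense in $\overline{f[A]}$. This suffices, because $L=f[M]\overline{f[A]}$.
\end{proof}

\section{Application to minimal flows for $n\geq4$}\label{sec:main}

We can now answer Question~\ref{q:main}. We state the theorem and two consequences first, and give the proof afterwards.

\begin{thm}\label{thm:main}
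Let $n\geq4$, and let $\Gamma$ be a lattice in $\SL_n(\R)$ or in its double cover. Then $Q=\Seq$ in every minimal $\Gamma$-flow. In particular, $Q$ is an equivalence relation.
\end{thm}

For $n\geq3$, every finite-dimensional unitary representation of $\SL_n(\Z)$ factors through some $\SL_n(\Z/q)$ (see \cite[\S16]{BMS} and \cite{St}). A minimal equicontinuous flow is a homogeneous space of a compact group in which the acting group has dense image. So the Peter--Weyl theorem gives the following.

\begin{cor}
Let $n\geq4$. Two points of a minimal $\SL_n(\Z)$-flow are regionally proximal if and only if they are identified in every finite factor. If the flow is connected, then all pairs are regionally proximal.
\end{cor}

A \emph{Bohr neighborhood} in $\Gamma$ is a set containing the preimage of a neighborhood of the identity under a homomorphism to a compact Hausdorff group.

\begin{cor}
Let $\Gamma$ be as in Theorem~\ref{thm:main}. Every finite partition of $\Gamma$ has a cell $B$ such that $BB^{-1}BB^{-1}$ is a Bohr neighborhood. If $\Gamma=\SL_n(\Z)$, this set contains a congruence subgroup.
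\end{cor}

\begin{proof}
Let $X$ be a minimal subflow of $\beta\Gamma$. Choose a cell $B$ for which the clopen set $W:=\overline B\cap X$ is nonempty. If $\gamma W\cap W\neq\emptyset$, then $\gamma\in BB^{-1}$.

The image $W'$ of $W$ in $X/\Seq$ is closed, and finitely many of its translates cover $X/\Seq$. So it has nonempty interior, and the set of $\gamma$ with $\gamma W'\cap W'\neq\emptyset$ is a Bohr neighborhood. For such a $\gamma$, Theorem~\ref{thm:main} shows that $W\times\gamma W$ meets $Q$. Since $\Gamma(W\times W)$ is a neighborhood of the diagonal, there is $\gamma'\in\Gamma$ such that both $\gamma'W$ and $\gamma'\gamma W$ meet $W$. Therefore $\gamma=\gamma'^{-1}(\gamma'\gamma)\in BB^{-1}BB^{-1}$. The last sentence follows from the fact on unitary representations recalled above.
\end{proof}

\setcounter{clm}{0}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Passing to the preimage, we may assume that $\Gamma$ is a lattice in $G$. Let $X$ be a minimal $\Gamma$-flow and $(x_1,x_2)\notin Q$. \emph{We have to find an equicontinuous factor which separates $x_1$ from $x_2$.}

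There are open sets $U\ni x_1$, $V\ni x_2$ and a finite open cover $(W_i)$ of $X$ such that $\Gamma(U\times V)$ misses each $W_i\times W_i$. After shrinking, we may assume that all these sets are cozero sets. The translates of the functions defining them determine a metrizable factor of $X$ in which the same configuration occurs. So we may assume that $X$ is metrizable. Put
\[
R=\overline{\Gamma(U\times V)},\qquad R_x=\{y\mid(x,y)\in R\},
\]
and fix a nonempty open set $W$ with $R\cap(W\times W)=\emptyset$.

Take $(\mu_g)$ from Lemma~\ref{lem:ergodic}, and $C,Z,\zeta,\chi,\kappa$ from Theorem~\ref{thm:model}. Fix a compatible metric on $Z$ and a probability measure $\eta$ on $G$ which is equivalent to the Haar measure. Put
\[
\sigma=\int_G\delta_g\otimes\mu_g\,d\eta(g),\qquad\bar\mu=\int_G\mu_g\,d\eta(g).
\]
Both measures are $\Gamma$-quasi-invariant, and $\chi_*\sigma=\zeta$. By minimality, $\bar\mu$ has full support.

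Let $L$ be the closure of the image of $D$ in $C$, and define
\[
\bar\kappa(z,z')=\int_L\kappa(z,cz')\,dc.
\]
By Theorem~\ref{thm:model}(3), $\bar\kappa$ is invariant under the diagonal action of $\Gamma\times D$. As an element of $L^2(Z^2)$, it is therefore invariant under the diagonal action of $C$.

\begin{clm}
There is $\delta>0$ such that $\bar\kappa(z,z')=0$ for almost all pairs with $\dist(z,z')<\delta$.
\end{clm}

\begin{proof}[Proof of Claim 1]
Let $f_g$ be the density of $\chi(g,\cdot)_*(\mu_g|_W)$ with respect to $\zeta$. By Theorem~\ref{thm:model}(2), it exists for almost all $g$, and $0\leq f_g\leq1$. The map $g\mapsto f_g\in L^2(Z)$ is measurable. It is not almost everywhere zero, because $\bar\mu(W)>0$. Choose $f\neq0$ in its essential range, and consider the continuous, nonnegative function
\[
I(c)=\iint\kappa(z,cz')f(z)f(z')\,d\zeta(z)\,d\zeta(z'),\qquad c\in L.
\]

By Theorem~\ref{thm:model}(4), for each $h\in\Omega$ and almost all $g$,
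\[
\iint\kappa(z,b(h)z')f_g(z)f_{gh}(z')\,d\zeta(z)\,d\zeta(z')=(\mu_g\otimes\mu_{gh})(R\cap W^2)=0.
\]
Fix $\varepsilon>0$. The set $B=\{g\mid\|f_g-f\|_2<\varepsilon\}$ has positive Haar measure. So there is a neighborhood $O$ of $1$ such that $B\cap Bh^{-1}$ has positive measure for all $h\in O$. Taking $g\in B\cap Bh^{-1}$ in the last display, we see that $I(b(h))\leq2\varepsilon$ for all $h\in O\cap\Omega$. By Corollary~\ref{cor:dense}, $I\leq2\varepsilon$ on $L$. As $\varepsilon$ was arbitrary, $I=0$.

Integrating over $L$, we find that $\bar\kappa$ is orthogonal to $f\otimes f$. Since $\bar\kappa$ is $C$-invariant, it is also orthogonal to
\[
q(z,z')=\int_Cf(cz)f(cz')\,dc.
\]
The function $q$ is nonnegative, and it is continuous because translations are continuous in $L^2(C)$. On the diagonal it equals $\|f\|_2^2>0$. Hence $\bar\kappa$ vanishes almost everywhere on the open neighborhood $\{q>0\}$ of the diagonal. The claim follows by compactness.
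\end{proof}

For a Borel set $B\subseteq X$, let $\Theta(B)\in L^1(Z)$ be the density with respect to $\zeta$ of the measure
\[
\int_Lc_*\chi_*(\sigma|_{G\times B})\,dc.
\]
The map $\Theta$ is monotone, and it satisfies
\[
\|\Theta(B)\|_1=\bar\mu(B),\qquad\|\Theta(B)-\Theta(B')\|_1\leq\bar\mu(B\mathbin{\triangle}B').
\]
Define $\theta(x)=\Theta(R_x)$ for every $x\in X$.

\begin{clm}
$\theta(x)=\bar\kappa(\chi(g,x),\cdot)$ for $\sigma$-almost all $(g,x)$.
\end{clm}

\begin{proof}[Proof of Claim 2]
By Theorem~\ref{thm:model}(4) and Fubini's theorem, almost every $(g,x)$ has the following property, where $z=\chi(g,x)$. For almost all $g'$ and $\mu_{g'}$-almost all $y$,
\[
1_R(x,y)=\kappa\big(z,b(g^{-1}g')\chi(g',y)\big).
\]
By Theorem~\ref{thm:model}(2), the measure $\chi(g',\cdot)_*(\mu_{g'}|_{R_x})$ then has the density $z'\mapsto\kappa(z,b(g^{-1}g')z')$. The average of this density over $L$ is $\bar\kappa(z,\cdot)$, whatever the value of $b(g^{-1}g')$. Now integrate with respect to $g'$.
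\end{proof}

The group $\Gamma$ acts on $L^1(Z)$ by the isometries $(\gamma F)(z)=F(\gamma^{-1}z)$.

\begin{clm}
There is a continuous, equivariant map $\hat\theta\colon X\to L^1(Z)$ which agrees with $\theta$ on a $\bar\mu$-conull set.
\end{clm}

\begin{proof}[Proof of Claim 3]
The function $z\mapsto\int\bar\kappa(z,z')\,d\zeta(z')$ is $C$-invariant in $L^2(Z)$, so it is almost everywhere equal to a constant $c_0$. By Claim 2 and Theorem~\ref{thm:model}(1), $\bar\mu$-almost every $x$ satisfies
\[
\bar\mu(R_x)=c_0\qquad\text{and}\qquad\theta(\gamma x)=\gamma\theta(x)\ \text{ for all }\gamma\in\Gamma.
\]
As $\Gamma$ is countable, these conditions hold on an invariant conull set $X_0$.

Suppose that $y_r\to y$, with all these points in $X_0$. Since $R$ is closed, $\limsup_r1_{R_{y_r}}\leq1_{R_y}$ pointwise, and so $\bar\mu(R_{y_r}\setminus R_y)\to0$. The sets $R_{y_r}$ and $R_y$ have the same measure, so $\bar\mu(R_{y_r}\mathbin{\triangle}R_y)\to0$. Thus $\theta|_{X_0}$ is continuous, and Lemma~\ref{lem:extension} applies.
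\end{proof}

The image of $\hat\theta$ is an equicontinuous factor of $X$. It remains to check that $\hat\theta(x_1)\neq\hat\theta(x_2)$.

For $x\in U$ we have $R_x\supseteq V$, and so $\theta(x)\geq\Theta(V)$. Conull sets are dense in $X$, so by continuity
\begin{equation}\label{eq:lower}
\hat\theta(x_1)\geq\Theta(V).
\end{equation}

Let $S$ be the support of the measure $\Theta(V)\zeta$. It contains the support of $\chi_*(\sigma|_{G\times V})$. By the three claims and the equality $\chi_*\sigma=\zeta$, for $\sigma$-almost all $(g,x)\in G\times V$ we have:
\begin{itemize}
\item $\chi(g,x)\in S$,
\item $\hat\theta(x)$ vanishes almost everywhere on the ball of radius $\delta$ around $\chi(g,x)$.
\end{itemize}
Since $\bar\mu$ has full support, we can choose such points $(g_r,y_r)$ with $y_r\to x_2$. Passing to a subsequence, we may assume that $\chi(g_r,y_r)\to z\in S$. Then $\hat\theta(x_2)$ vanishes almost everywhere on the ball of radius $\delta/2$ around $z$. On the other hand, $\hat\theta(x_1)$ has positive integral over this ball, by \eqref{eq:lower} and because $z\in S$. Hence $\hat\theta(x_1)\neq\hat\theta(x_2)$.
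\end{proof}

\section{The threshold for $\SL_n(\Z)$}\label{sec:low}

\subsection{The cases $n=2$ and $n=3$}

We now show that the cells missed in Lemma~\ref{lem:signs} give counterexamples. For $n=2$, the flow below is a finite cover of the projective line, as in McMahon's example \cite{Mc1}. For $n=3$, it is a flow on the three-dimensional sphere.

Let $Y=G/AN^+$. By the Iwasawa decomposition, $Y$ is homeomorphic to $\Spin(n)$, so it is compact and connected.

\begin{lem}\label{lem:Y}
Let $n\geq2$, and let $\Lambda$ be a lattice in $G$. Then $Y$ is a minimal $\Lambda$-flow, and $\Seq=Y^2$.
\end{lem}

\begin{proof}
Choose $a\in A$ such that $a^{-r}ua^r\to1$ as $r\to\infty$, for all $u\in N^-$. By Poincar\'e recurrence, for almost all $g\in G$ there are $\lambda_j\in\Lambda$ and $r_j\to\infty$ with $\lambda_jga^{r_j}\to g$. Then, for all $u\in N^-$,
\begin{equation}\label{eq:contract}
\lambda_jguAN^+=(\lambda_jga^{r_j})(a^{-r_j}ua^{r_j})AN^+\longrightarrow gAN^+.
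\end{equation}

Any given point of $G/P^+$ lies in $gN^-P^+/P^+$ for almost all $g$. By \eqref{eq:contract}, its orbit is dense, so $G/P^+$ is minimal. The finite group $M$ acts on $Y$ on the right, and $Y/M=G/P^+$. Hence the $M$-translates of a minimal subflow of $Y$ cover $Y$. They are closed, and any two are equal or disjoint. By connectedness, $Y$ is minimal.

By \eqref{eq:contract}, there is a nonempty open set $O\subseteq Y$ with $O\times O\subseteq Q$. Its translates cover $Y$, so all classes of $\Seq$ are open. By connectedness, there is only one class.
\end{proof}

\begin{thm}\label{thm:low}
Let $n\in\{2,3\}$. For every lattice $\Lambda$ in $G$, the relation $Q$ in the minimal $\Lambda$-flow $Y$ is not transitive. Moreover, $\SL_n(\Z)$ has a minimal metrizable flow in which $Q$ is not transitive.
\end{thm}

\begin{proof}
For the first assertion, by Lemma~\ref{lem:Y} and Fact~\ref{fct:EG}, it is enough to show that $Q\neq Y^2$. By Lemma~\ref{lem:signs}, there is $x\in wM$ different from all $x_\epsilon$. The set
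\[
\Omega_x=N^+xAN^+=\{h\in\Omega\mid b(h)\in w^{-1}xA\}
\]
is open, and it is invariant under multiplication by $AN^+$ on both sides. By Lemma~\ref{lem:bruhat}, it contains no element $y(t)$.

The elements $y(t)$ are dense in $N^-$. This is clear for $n=2$. For $n=3$, the entries of $y(t)$ below the diagonal are $t_1+t_3$, $t_2$ and $t_2t_3$. Therefore $\Omega_x$ misses $N^-$, and so it misses the neighborhood $N^-AN^+$ of $1$. Consequently,
\[
\{(gAN^+,g'AN^+)\mid g^{-1}g'\in\Omega_x\}
\]
is a nonempty, open, invariant subset of $Y^2$ whose closure misses the diagonal. It is disjoint from $Q$.

Next, we check that some finite index subgroup $\Lambda$ of $\SL_n(\Z)$ lifts isomorphically to $G$. For $n=2$, take a free subgroup of finite index. For $n=3$, the natural homomorphism $\St_3(\Z)\to G$ sends $w_{12}(1)^4$ to $s_1^{-4}=-1$. By Fact~\ref{fct:K2}(2), it identifies $\St_3(\Z)$ with the preimage of $\SL_3(\Z)$. By Fact~\ref{fct:K2}(3), the image of $\St_3(\Z)$ in $\St(\Z/4)$ is finite, and $\{-1,-1\}$ is nontrivial there. So the kernel of this map projects isomorphically onto a subgroup $\Lambda$ of finite index.

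The lift of $\Lambda$ is a lattice in $G$. The induced flow $\SL_n(\Z)\times_\Lambda Y$ is a finite union of copies of $Y$, and it is minimal. Since the index is finite, its regionally proximal relation restricts on $Y$ to that of the $\Lambda$-flow $Y$. So it is not transitive.
\end{proof}

Theorems~\ref{thm:main} and~\ref{thm:low} together give the equivalence from the abstract.

\begin{cor}
Let $n\geq2$. The regionally proximal relation is an equivalence relation in every minimal $\SL_n(\Z)$-flow if and only if $n\geq4$.
\end{cor}

\subsection{Further remarks}

A minimal flow which has an invariant probability measure and no nontrivial equicontinuous factor is weakly mixing, i.e.\ its square is topologically transitive \cite{Mc2}. This companion of McMahon's theorem does not extend to our groups.

\begin{rem}
Let $n\geq4$, and let $\Gamma$ be a lattice in $\SL_n(\R)$. By Lemma~\ref{lem:Y}, the $\Gamma$-flow $Y/\{\pm1\}\cong\SO(n)$ is minimal and has no nontrivial equicontinuous factor. By Theorem~\ref{thm:main}, all its pairs are regionally proximal. However, the $2^{n-1}$ components of the big cell of $\SL_n(\R)$ give pairwise disjoint, nonempty, open, invariant subsets of its square. So it is not weakly mixing.
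\end{rem}

We have considered only special linear groups, and we leave the following question open.

\begin{ques}
For which lattices in simple Lie groups of real rank at least $2$ is $Q$ an equivalence relation in every minimal flow?
\end{ques}

\end{document}
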